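\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{THM}{Theorem}[section]
\newtheorem{PROP}{Proposition}[section]
\newtheorem{REM}{Remark}[section]
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\A}[1]{\textbf{(#1)}}

\begin{document}

\title[Concentration Bounds for the Chromatic Number]{Optimal Gaussian Concentration Bounds for the Chromatic Number of a Dense Random Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two concentration bounds for the chromatic number $\chi_n$ of the random graph $G(n,p)$, with $p\in(0,1)$ fixed. The first is
$\P[|\chi_n-\E\chi_n|\ge r]\le 2\exp(-cr^2\log^3n/n)$ for all $r\ge0$, and the factor $n/\log^3 n$ is optimal. This determines the order of the best constant in the Shamir--Spencer inequality. It also narrows Alon's concentration window from $\sqrt n/\log n$ to $\sqrt n/\log^{3/2}n$. The second bound states that, on average over $n$, the variance of $\chi_n$ is $O(n\log\log n/\log^4n)$. Both proofs estimate the increments of a backward value function along the vertex exposure, and show that essentially only the last $n/\log n$ vertices contribute.
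\end{abstract}
\subjclass[2020]{05C80, 05C15, 60E15}
\keywords{Gaussian concentration, chromatic number, random graphs, vertex exposure, hypercontractivity}
\maketitle

\section{Statement of the Problem}

Fix $p\in(0,1)$ and put $q=1-p$, $b=1/q$. The random graph $G(n,p)$ on $[n]=\{1,\dots,n\}$ is the terminal value of the evolution scheme
\begin{equation}\label{SCHEME}
G_i=G_{i-1}\cup\{i\}\cup\{iw:\ w<i,\ x_{iw}=1\},\quad 1\le i\le n,\qquad G_0=\emptyset,
\end{equation}
where the $x_{iw}=x_{wi}$ are independent Bernoulli variables with mean $p$. The innovation at step $i$ is $Y_i=(x_{iw})_{w<i}$, and $\F_i=\sigma(Y_1,\dots,Y_i)$. We write $\chi_n$ for the chromatic number of $G_n$. Let $K_n$ be the least $K$ for which the Gaussian concentration bound
\begin{equation}\label{GC}
\P[|\chi_n-\E\chi_n|\ge r]\le 2\exp(-r^2/K),\qquad r\ge0, \tag{$GC(K)$}
\end{equation}
holds. Changing one innovation changes $\chi_n$ by at most one. From this, Shamir and Spencer \cite{SS} deduced that $K_n=O(n)$.

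We address two questions. What is the true order of $K_n$, and does it give a narrower concentration window than the known one? Can the variance be reduced further if a small proportion of the values of $n$ is excluded?

Logarithms without a base are natural. The constants $c,C>0$ depend only on $p$ and may change from line to line. An integer is called large if it exceeds a threshold depending only on $p$.

\subsection{Gaussian Bound for a Given Number of Vertices}\label{INTRO1}

The asymptotic value of $\chi_n$ was found by Bollob\'as \cite{B88}. McDiarmid \cite{McD} proved that, with probability tending to one,
$\chi_n=n/(2\log_bn-2\log_b\log_bn+O(1))$; see \cite{H18} for a finer estimate. Since $K_n=O(n)$, it follows that
\begin{equation}\label{MEAN}
\E\chi_n=\frac n{2\log_bn}\Big(1+O\Big(\frac{\log\log n}{\log n}\Big)\Big).
\end{equation}
The size of the fluctuations is a long-standing problem, see \cite{B04}. Alon showed that $\chi_n$ lies with high probability in an interval of length $\omega(n)\sqrt n/\log n$, for any $\omega(n)\to\infty$; see \cite[\S7.9]{AS} and Scott \cite{Sc}. Surya and Warnke \cite{SW} extended this logarithmic gain to sparser graphs. For constant $p$, we know of no improvement on Alon's bound.

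We first replace $\chi_n$ by a penalized version $F$, in which a vertex may be left uncoloured at a price $\theta\asymp1/\log n$. This is a variant of the vertex deletion device of \cite{Lu} and of Alon's argument, and by itself it only recovers Alon's bound. We then write
\begin{equation}\label{DEC}
F(G_n)-\E F(G_n)=\sum_{i=1}^nD_i,\qquad D_i=v_i(G_i)-v_{i-1}(G_{i-1}),
\end{equation}
where $v_i(G):=\E[F(G_n)\mid G_i=G]$ is the backward value function.

Our guide is the treatment of Euler schemes and Robbins--Monro algorithms by Frikha and Menozzi \cite{FM}. They use the same decomposition, and bound at each step the sensitivity of the backward function to the current innovation. For a Robbins--Monro algorithm the flow contracts, so this sensitivity is much smaller at early steps than at late ones.

The scheme \eqref{SCHEME} has no contraction, but we show that it behaves in the same way. Up to a negligible term, $\E D_i^2$ is at most $\theta^2(i/n)^{c\log n}$. There are two reasons.
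\begin{itemize}
\item[-] Unless $i$ is very close to $n$, the function $Y_i\mapsto v_i(G_i)$ has almost no Fourier weight in degrees between $1$ and $c\log n$. Indeed, few edges are pivotal, and the unexposed vertices share them equally.
\item[-] A Fourier coefficient of degree $l$ is visible at time $i$ only if the $l$ vertices it involves have already been exposed. By symmetry this costs a factor $(i/n)^l$.
\end{itemize}
Both facts persist under exponential tilting, which is what yields a Gaussian bound.

The use of hypercontractivity to gain a logarithm from small influences goes back to \cite{KKL,Ta} and, for variance bounds, to \cite{BKS}. Its combination with the symmetries of graphs was developed for Boolean properties in \cite{FK,BK,KKLMS}. The idea of applying it only to the edges at a few vertices, where symmetry forces small influences, is one that the author recalls from recent work on the Friedgut--Kalai conjecture, without being able to give a precise reference. No result of these works is used below.

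\subsection{Variance Bound for Most Numbers of Vertices}

Heckel \cite{H21} proved that $\chi_n$ is not always concentrated on fewer than $n^{1/4-\varepsilon}$ values, and Heckel and Riordan \cite{HR} raised the exponent to $1/2-\varepsilon$. For $p=1/2$, their work and that of Heckel and Panagiotou \cite{HP} show that the window has length at least $c\sqrt n\log\log n/\log^3n$ for infinitely many $n$. This is conjectured in \cite{HR} to be the order of the worst case.

These lower bounds come from planting independent sets and comparing different values of $n$. We use the same device to obtain an upper bound. Suppose that a late increment $D_j$ has a large variance. Then a set of about $2\log_bn$ vertices can be made unusually expensive to colour. But this set can also be made independent at almost no cost in probability, and it then needs only one colour. The two facts are compatible only if $\E\chi_n$ grows more slowly near $n$ than \eqref{MEAN} predicts, which cannot happen often.

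\section{Main Results}

\subsection{Deviations of the Chromatic Number}

\begin{THM}[Optimal Gaussian concentration]\label{THM1}
For every $p\in(0,1)$ there are $c,C>0$ such that, for all $n\ge2$,
$$
c\,\frac n{\log^3n}\le K_n\le C\,\frac n{\log^3n}.
$$
In particular $\Var\chi_n\le 2Cn/\log^3n$. For any $\omega(n)\to\infty$, with probability tending to one,
$$
|\chi_n-\E\chi_n|\le\omega(n)\frac{\sqrt n}{\log^{3/2}n}.
$$
\end{THM}

The lower bound on $K_n$ is elementary. It comes from deviations of order $n/\log n$, so it says nothing about typical fluctuations. It does show that no inequality of the form \eqref{GC} can give a narrower window.

\subsection{Averaged Variance}

\begin{THM}[Variance bound for most $n$]\label{THM2}
For every $p\in(0,1)$ there is $C>0$ such that, for all $N\ge3$,
$$
\frac1N\sum_{n=N+1}^{2N}\Var\chi_n\le C\,\frac{N\log\log N}{\log^4N}.
$$
\end{THM}

By the inequalities of Markov and Chebyshev, the window therefore has length at most $\omega(N)\sqrt{N\log\log N}/\log^2N$ for all but $o(N)$ integers $n\in(N,2N]$.

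\begin{REM}[What remains open]
Theorem \ref{THM1} settles the order of $K_n$, but not that of the window. For $p=1/2$, the worst case window is now known to lie between $\sqrt n\log\log n/\log^3n$ and $\sqrt n/\log^{3/2}n$. We do not prove the conjecture of \cite{HR}.
\end{REM}

\section{Abstract concentration properties for a general graph parameter}\label{ABS}

In this section $n$ is large and $F$ is a real function on the graphs with vertex set $[n]$. We also write $F$ for $F(G_n)$. We assume that, for some $\theta>0$:
\begin{itemize}
\item[\A{HS}] $F$ is invariant under permutations of the vertices.
\item[\A{HL}] $|F(G)-F(G')|\le\theta$ whenever $G$ and $G'$ differ only in edges containing one given vertex.
\item[\A{HP}] Adding an edge never decreases $F$. For every $G$ and every vertex $v$, at most $A:=n^{1/40}$ non-edges containing $v$ increase $F$ when added.
\end{itemize}
The increments \eqref{DEC} then satisfy $|D_i|\le\theta$. Put $d_i=\E D_i^2$. For $\lambda\in\R$, set
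$$
\kappa=|\lambda|\theta,\qquad g=e^{\lambda F},\qquad d\P_\lambda=\frac g{\E g}\,d\P,\qquad Z_i=\E[g\mid\F_i],\qquad R_i=\frac{Z_i}{Z_{i-1}}.
$$
Thus $R_i$ is the conditional density of $Y_i$ given $\F_{i-1}$ under $\P_\lambda$, relative to its law under $\P$. We measure the sensitivity at step $i$ by
$$
\delta_i:=\E_\lambda\big[\,\E[(R_i-1)^2\mid\F_{i-1}]\,\big].
$$
By \A{HL}, changing $Y_i$ multiplies $Z_i$ by at most $e^\kappa$. Since $\E[R_i\mid\F_{i-1}]=1$, this gives
\begin{equation}\label{APRIORI}
e^{-\kappa}\le R_i\le e^\kappa,\qquad\delta_i\le\kappa^2e^{2\kappa}.
\end{equation}
Also $R_i=1+\lambda D_i+O(\lambda^2)$ as $\lambda\to0$, so that $\delta_i/\lambda^2\to d_i$.

We use the hypercontractive inequality for biased bits \cite[\S10.1]{OD}, in the following form. Let $\rho=2^{-1/2}\min(p,q)^{1/6}$. Let $h$ be a function of finitely many independent Bernoulli$(p)$ variables $x_w$, and let $\widehat h(T)$ be its coefficients in the orthonormal basis $\prod_{w\in T}(x_w-p)/\sqrt{pq}$. Then
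\begin{equation}\label{HYP}
\sum_T\rho^{2|T|}\,\widehat h(T)^2\le\big(\E|h|^{3/2}\big)^{4/3}.
\end{equation}
Finally, put $J=\log n/(60\log(1/\rho))$, so that $\rho^{-2J}=n^{1/30}$.

\begin{PROP}[Control of the early increments]\label{DECAY}
For all $\lambda\in\R$ and all $1\le i\le j\le n+1-\sqrt n$,
\begin{equation}\label{DECAY1}
\delta_i\le C\kappa^2e^{3\kappa}n^{-1/10}+(i/j)^J\delta_j.
\end{equation}
Consequently,
\begin{equation}\label{DECAY2}
d_i\le C\theta^2n^{-1/10}+(i/j)^Jd_j.
\end{equation}
\end{PROP}

\begin{proof}
For $T\subset[j-1]$ let $\varphi_{j,T}=\prod_{w\in T}(x_{jw}-p)/\sqrt{pq}$. Expand
$$
R_j=1+\sum_{\emptyset\ne T\subset[j-1]}\gamma_j(T)\varphi_{j,T}.
$$
The coefficients are $\F_{j-1}$-measurable, and
\begin{equation}\label{COEF}
\gamma_j(T)=\E[R_j\varphi_{j,T}\mid\F_{j-1}]=\E_\lambda[\varphi_{j,T}\mid\F_{j-1}],\qquad
\delta_j=\sum_{T\ne\emptyset}\E_\lambda[\gamma_j(T)^2].
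\end{equation}

\emph{Step 1: low degrees.} For a pair $e$ of vertices, let $\partial_e$ denote the value at $x_e=1$ minus the value at $x_e=0$. By \A{HP}, $\partial_eg$ has a constant sign. By \A{HL}, $|\partial_eg|\le\kappa e^\kappa g$, whatever the value of $x_e$. Using \A{HP} again, for every vertex $v$,
\begin{equation}\label{PIV}
\sum_{u\ne v}(1-x_{uv})|\partial_{uv}g|\le A\kappa e^\kappa g.
\end{equation}
For $w<j$ put
$$
h_w=|\partial_{jw}R_j|=\frac{\E[\,|\partial_{jw}g|\mid\F_j]}{Z_{j-1}},\qquad m_w=\E[h_w\mid\F_{j-1}].
$$
By \eqref{APRIORI}, $h_w\le\kappa e^\kappa R_j\le\kappa e^{2\kappa}$.

Let $w<j\le u$. The variable $x_{uw}$ is independent of the pair $(\partial_{uw}g,\F_{j-1})$. By \A{HS}, the vertices $u$ and $j$ play the same role given $\F_{j-1}$. Hence
$$
\E[(1-x_{uw})|\partial_{uw}g|\mid\F_{j-1}]=q\,m_wZ_{j-1}.
$$
Take conditional expectations in \eqref{PIV}, first with $v=j$ and then with $v=w$. This gives
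$$
\sum_{w<j}m_w\le\frac{A\kappa e^\kappa}q,\qquad\max_{w<j}m_w\le\frac{A\kappa e^\kappa}{q(n-j+1)}.
$$
Now $\pm\sqrt{pq}\,h_w=\sum_{T\ni w}\gamma_j(T)\varphi_{j,T\setminus\{w\}}$. Applying \eqref{HYP} conditionally on $\F_{j-1}$, we get
$$
\sum_{T\ni w}\rho^{2|T|}\gamma_j(T)^2\le\big(\E[h_w^{3/2}\mid\F_{j-1}]\big)^{4/3}\le(\kappa e^{2\kappa})^{2/3}m_w^{4/3}.
$$
Sum over $w$, and recall that $n-j+1\ge\sqrt n$. We obtain, surely,
\begin{equation}\label{LOW}
\sum_{1\le|T|\le J}\gamma_j(T)^2\le C\rho^{-2J}\kappa^2e^{3\kappa}A^{4/3}n^{-1/6}=C\kappa^2e^{3\kappa}n^{-1/10}.
\end{equation}

\emph{Step 2: comparison of times $i$ and $j$.} The measure $\P_\lambda$ is invariant under permutations of the vertices. So $\beta_l:=\E_\lambda[\gamma_j(T)^2]$ depends only on $l=|T|$, and $\delta_j=\sum_{l\ge1}\binom{j-1}l\beta_l$.

Let $T\subset[i-1]$. Exchanging the vertices $i$ and $j$ does not affect $G_{i-1}$, so \eqref{COEF} gives
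$$
\gamma_i(T)=\E_\lambda[\varphi_{i,T}\mid\F_{i-1}]=\E_\lambda[\varphi_{j,T}\mid\F_{i-1}]=\E_\lambda[\gamma_j(T)\mid\F_{i-1}].
$$
By Jensen's inequality,
$$
\delta_i\le\sum_{l\ge1}\binom{i-1}l\beta_l\le\sum_{l\ge1}\Big(\frac ij\Big)^l\binom{j-1}l\beta_l.
$$
The terms with $l\le J$ are bounded by \eqref{LOW}. The others sum to at most $(i/j)^J\delta_j$. This proves \eqref{DECAY1}. Dividing by $\lambda^2$ and letting $\lambda\to0$ gives \eqref{DECAY2}.
\end{proof}

\begin{PROP}[Gaussian concentration for a graph parameter]\label{GAUSS}
Under \A{HS}, \A{HL} and \A{HP}, for all $r\ge0$,
$$
\P[|F-\E F|\ge r]\le2\exp\Big(-\frac{c\,r^2\log n}{\theta^2n}\Big).
$$
\end{PROP}

\begin{proof}
Let $\Lambda(\lambda)=\log\E e^{\lambda(F-\E F)}$. The relative entropy of $\P_\lambda$ with respect to $\P$ is
$$
\mathcal H:=\lambda\Lambda'(\lambda)-\Lambda(\lambda)=\sum_{i=1}^n\E_\lambda\log R_i.
$$
We have $\log R_i\le\kappa$. Since $\log x\le x-1$, we also have
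$$
\E_\lambda[\log R_i\mid\F_{i-1}]=\E[R_i\log R_i\mid\F_{i-1}]\le\E[(R_i-1)^2\mid\F_{i-1}].
$$
Therefore $\mathcal H\le\sum_i\min(\kappa,\delta_i)$. We claim that
\begin{equation}\label{ENT}
\mathcal H\le C\kappa^2n/\log n.
\end{equation}
If $\kappa\ge(\log n)/60$, this follows from $\mathcal H\le n\kappa$. Suppose then that $\kappa<(\log n)/60$, so that $e^{3\kappa}\le n^{1/20}$. Take $j=\lfloor n-\sqrt n\rfloor$.

There are at most $2\kappa n/J+\sqrt n+2$ indices $i\ge j-2\kappa j/J$. For each of them, \eqref{APRIORI} gives $\min(\kappa,\delta_i)\le e^2\min(\kappa,\kappa^2)$. Together they contribute at most $C\kappa^2(n/J+\sqrt n)$.

For the other indices, \eqref{DECAY1} and \eqref{APRIORI} give
$$
\delta_i\le C\kappa^2n^{-1/20}+\kappa^2\exp\big(2\kappa-J(j-i)/j\big).
$$
The exponent is negative for these indices, and it drops by $J/j$ each time $i$ decreases by one. They therefore contribute at most $C\kappa^2n^{19/20}+\kappa^2(1+n/J)$. This proves \eqref{ENT}.

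We finish with Herbst's argument \cite{Le}. By \eqref{ENT}, $(\Lambda(\lambda)/\lambda)'=\mathcal H/\lambda^2\le C\theta^2n/\log n$, and $\Lambda(\lambda)/\lambda\to0$ as $\lambda\to0$. Hence $\Lambda(\lambda)\le C\lambda^2\theta^2n/\log n$ for all real $\lambda$. The exponential Markov inequality completes the proof.
\end{proof}

\section{Gaussian Bound: Proof of the Main Results}\label{SEC4}

Let $N$ be large, and set
$$
\theta=\frac{8\log(4/q)}{\log N},\qquad a=\lceil\log^2N\rceil.
$$
A \emph{partial colouring} of a finite graph $G$ is a family of disjoint non-empty independent sets, each of size at most $a$. Its cost is the number of sets plus $\theta$ times the number of uncovered vertices. Let $F(G)$ be the least cost of a partial colouring. Then $0\le F(G)\le\theta|V(G)|$. For every vertex $v$ and every independent set $I$ of size at most $a$,
\begin{equation}\label{FPROP}
F(G-v)\le F(G)\le F(G-v)+\theta,\qquad F(G)\le F(G-I)+1.
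\end{equation}

For $N\le n\le2N$, the function $F$ satisfies the assumptions of Section \ref{ABS}. Indeed, \A{HS} is clear and \A{HL} follows from \eqref{FPROP}. Adding an edge cannot decrease $F$. An optimal partial colouring remains valid after a non-edge $vw$ is added, unless $v$ and $w$ lie in the same set. For a given $v$, this leaves fewer than $a\le n^{1/40}$ choices of $w$, which gives \A{HP}.

The error made in replacing $\chi_n$ by $F$ is controlled by the next proposition, proved in Section \ref{APP1}.

\begin{PROP}[Control of the penalization error]\label{PEN}
For $N$ large, $n\le2N$ and $u\ge N^{1/4}$,
$$
\P[\chi_n-F(G_n)>u]\le\exp(-cu^2N^{-1/4}),\qquad\P[F(G_n)-\chi_n>u]\le\exp(-cu\log^4N).
$$
In particular $\E[(\chi_n-F(G_n))^2]\le C\sqrt N$.
\end{PROP}

Since $0<K_n<\infty$ for every $n\ge2$, it is enough to prove Theorem \ref{THM1} for large $n$.

\medskip\noindent\emph{Upper bound.} Take $N=n$ and $\sigma^2=n/\log^3n$. Let $r\ge\sigma$. Then $r/3$ exceeds both $n^{1/4}$ and $|\E\chi_n-\E F|\le Cn^{1/4}$. Hence
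$$
\P[|\chi_n-\E\chi_n|\ge r]\le\P[|F-\E F|\ge r/3]+\P[|\chi_n-F|>r/3].
$$
By Proposition \ref{GAUSS}, the first term is at most $2\exp(-cr^2/\sigma^2)$. The second term vanishes if $r/3>n$, and otherwise obeys the same bound by Proposition \ref{PEN}. Since $\min(1,4e^{-x})\le2e^{-x/2}$, we get
$$
\P[|\chi_n-\E\chi_n|\ge r]\le2\exp(-cr^2/\sigma^2).
$$
If we take $c\le\log2$, this also holds for $r<\sigma$. Thus $K_n\le C\sigma^2$. Integrating \eqref{GC} gives $\Var\chi_n\le2K_n$.

\medskip\noindent\emph{Lower bound.} Fix a partition of $[n]$ into $\lceil n/\ell\rceil$ sets of size at most $\ell=\lceil6\log_bn\rceil$. With probability at least $q^{n\ell/2}$ all these sets are independent, and then $\chi_n\le n/(5\log_bn)$. By \eqref{MEAN}, $\E\chi_n\ge n/(3\log_bn)$. So, with $r=2n/(15\log_bn)$,
$$
q^{n\ell/2}\le2\exp(-r^2/K_n).
$$
This gives $K_n\ge cr^2/(n\log n)\ge cn/\log^3n$. \qed

\section{Variance Bound: Proof of the Main Results}

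We may assume that $N$ is large. We keep the function $F$ of Section \ref{SEC4}, and set
$$
f(n)=\E F(G_n),\qquad s=\Big\lceil\frac N{\log^3N}\Big\rceil,\qquad k=\Big\lfloor2\log_b\frac N{\log^6N}\Big\rfloor.
$$
For $N<n\le2N$ let $j=n-s+1$, and let $d^{(n)}$ denote $d_j=\E D_j^2$ in the decomposition \eqref{DEC} of $F(G_n)$. We use \eqref{DECAY2} for $i\le j$, and $d_i\le\theta^2$ for $i>j$. This gives
\begin{equation}\label{VARF}
\Var F(G_n)=\sum_{i=1}^nd_i\le C\,\frac N{\log N}\,d^{(n)}+C\,\frac N{\log^5N}.
\end{equation}
It remains to bound $d^{(n)}$.

\begin{PROP}[Control of a late increment]\label{LATE}
For $N<n\le2N$,
$$
d^{(n)}\le\frac\theta k\big(1-f(n)+f(n-k)+N^{-1/3}\big).
$$
\end{PROP}

\begin{proof}
Let $B=\{j,\dots,n\}$, so that $|B|=s$, and let $I$ consist of the first $k$ elements of $B$. For $u\in B$ let $y_u=(x_{uw})_{w<j}$. The increment $D_j$ is a function of $(G_{j-1},y_j)$. Let $\theta\psi_u$ be the same function evaluated at $(G_{j-1},y_u)$. Given $\F_{j-1}$, the $\psi_u$ are independent and centred, with values in $[-1,1]$. Define a probability measure by
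$$
d\Q=\prod_{u\in I}(1+\psi_u)\,d\P.
$$
We bound $\E_\Q F$ from below and from above.

\emph{Step 1: lower bound.} For $S\subset B$ put $\psi_S=\prod_{u\in S}\psi_u$. By \A{HS}, $c_l:=\E[F\psi_S\mid\F_{j-1}]$ depends only on $l=|S|$. Moreover $\E c_1=\E[FD_j]/\theta=d^{(n)}/\theta$.

Given $\F_{j-1}$, the $\psi_S$ are orthogonal and have norm at most one. For $l\ge1$, Bessel's inequality gives
$$
\binom slc_l^2\le\Var(F\mid\F_{j-1})\le\theta^2s.
$$
Since $\binom kl^2/\binom sl\le(k^2/s)^l$, we deduce that
\begin{equation}\label{QLOW}
\E_\Q F=f(n)+\sum_{l=1}^k\binom kl\E c_l\ge f(n)+\frac{k\,d^{(n)}}\theta-\frac{2\theta k^2}{\sqrt s}.
\end{equation}

\emph{Step 2: upper bound.} Let $G'$ be obtained from $G_n$ by deleting all edges inside $I$. Under $\Q$, the graph $G'-I$ has law $G(n-k,p)$. Since $k\le a$, \eqref{FPROP} gives
\begin{equation}\label{QUP}
\E_\Q F(G')\le1+f(n-k).
\end{equation}

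To compare $G'$ with $G_n$, we hide $I$ in a larger set. Work under $\Q$. Mark every vertex of $I$. Given $G_n$, mark each $u\in B\setminus I$ independently with probability $(1+\psi_u)/2$. Let $H$ be the set of marked vertices, and let $\mathcal G=\sigma(G_{j-1},H)$. Then $|H|-k$ is binomial with parameters $s-k$ and $1/2$, so $\Q[|H|<s/3]\le e^{-cs}$.

Given $\mathcal G$, the vectors $y_u$, $u\in B$, are independent. Relative to their law under $\P$, they have density $1+\psi_u$ for $u\in H$ and $1-\psi_u$ for $u\notin H$. The edges inside $B$ are independent of these vectors and keep their original law. This has two consequences.

First, the innovations $Y_j,\dots,Y_n$ are independent given $\mathcal G$. By \A{HL}, $\Var_\Q(F\mid\mathcal G)\le\theta^2s$.

Second, the conditional law of $G_n$ is invariant under permutations of $H$. So $\E_\Q[F(G')\mid\mathcal G]$ is unchanged if we delete the edges inside a uniformly chosen $k$-subset of $H$ instead of $I$. Relative to the conditional law of $G_n$, the resulting graph has density $L=X/\E_\Q[X\mid\mathcal G]$, where $X$ is the number of independent $k$-subsets of $H$.

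The graph induced on $H$ has conditional law $G(|H|,p)$. When $|H|\ge s/3$, the second moment estimate of Section \ref{APP2} gives
\begin{equation}\label{SECOND}
\Var_\Q(L\mid\mathcal G)\le Ck^5/s^2.
\end{equation}
On this event, by the Cauchy--Schwarz inequality,
$$
\big|\E_\Q[F(G')-F(G_n)\mid\mathcal G]\big|=\big|\operatorname{Cov}_\Q(F,L\mid\mathcal G)\big|\le C\theta k^{5/2}/\sqrt s.
$$
Since $0\le F\le2N$, it follows from \eqref{QUP} that
$$
\E_\Q F\le1+f(n-k)+C\theta k^{5/2}/\sqrt s+2Ne^{-cs}.
$$
Compare this with \eqref{QLOW}. For large $N$ the error terms add up to at most $N^{-1/3}$, and the proposition follows.
\end{proof}

We now average over $n$. Put $\varepsilon_N=\log\log N/\log N$, so that $k=2(1+O(\varepsilon_N))\log_bN$. By \eqref{MEAN} and Proposition \ref{PEN},
$$
f(2N)-f(N)=\frac Nk\,(1+O(\varepsilon_N)).
$$
By \eqref{FPROP}, $0\le f(n)-f(n-1)\le\theta$ for all $n$. Therefore
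\begin{align*}
\sum_{n=N+1}^{2N}\big(f(n)-f(n-k)\big)&=\sum_{l=0}^{k-1}\big(f(2N-l)-f(N-l)\big)\\
&\ge k\big(f(2N)-f(N)-\theta k\big)\ge N(1-C\varepsilon_N).
\end{align*}
Proposition \ref{LATE} now gives
$$
\frac1N\sum_{n=N+1}^{2N}d^{(n)}\le\frac{C\theta\varepsilon_N}k\le C\,\frac{\log\log N}{\log^3N}.
$$
By Proposition \ref{PEN}, $\Var\chi_n\le2\Var F(G_n)+C\sqrt N$. Together with \eqref{VARF}, this proves Theorem \ref{THM2}. \qed

\appendix
\section{Technical results}

\subsection{Proof of Proposition \ref{PEN}}\label{APP1}

Put $w_0=uN^{-1/8}$, so that $w_0\ge N^{1/8}$. Consider the event that every set of $w\ge w_0$ vertices contains at least $\frac q2\binom w2$ non-edges. By Hoeffding's inequality, it fails with probability at most
$$
\sum_{w\ge w_0}(2N)^w\exp\big(-q^2w(w-1)/4\big)\le\exp(-cw_0^2).
$$
On this event, every set $W$ with $|W|\ge w_0$ contains a vertex with at least $q|W|/4$ non-neighbours in $W$.

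Start from any set of at least $u$ vertices. Choose such a vertex, pass to its non-neighbours in the set, and repeat. After $l$ steps, at least $(q/4)^lu$ vertices remain, and this is at least $w_0$ as long as $l\le1/\theta$. So every set of at least $u$ vertices contains an independent set of size at least $1/\theta$.

Removing such sets one after another, we can colour any set $U$ of vertices with at most $\theta|U|+u$ colours. Take for $U$ the uncovered set of an optimal partial colouring. This gives $\chi_n\le F(G_n)+u$, and proves the first bound.

For the second bound, take an optimal proper colouring of $G_n$. Cut each class into sets of size exactly $a$ and at most one smaller set. This shows that $F(G_n)\le\chi_n+M$, where $M$ is the largest number of disjoint independent sets of size $a$. For every integer $z\ge1$,
$$
\P[M\ge z]\le\big((2N)^aq^{a(a-1)/2}\big)^z\le\exp(-cza^2).
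$$
Taking $z=\lceil u\rceil$ proves the second bound.

Finally $|\chi_n-F(G_n)|\le2N$, so the moment estimate follows from the case $u=N^{1/4}$. \qed

\subsection{Proof of \eqref{SECOND}}\label{APP2}

Let $m\ge s/3$, and let $X$ count the independent $k$-sets of $G(m,p)$. Two independent uniform $k$-subsets of $[m]$ share $l$ elements with probability at most $\binom kl(k/m)^l\le(k^2/m)^l$. The overlaps $l=0$ and $l=1$ contribute at most one to $\E X^2/(\E X)^2$. Hence
$$
\frac{\Var X}{(\E X)^2}\le\sum_{l=2}^kt_l,\qquad t_l:=\Big(\frac{k^2}m\Big)^lb^{\,l(l-1)/2}.
$$
The sequence $\log t_l$ is convex, so the sum is at most $k\max(t_2,t_k)$. We have $t_2\le Ck^4/s^2$. Moreover $b^{k/2}\le N/\log^6N$ and $m\ge N/(3\log^3N)$, so that
$$
t_k\le\Big(\frac{k^2b^{k/2}}m\Big)^k\le\Big(\frac C{\log N}\Big)^k\le N^{-2}
$$
for large $N$. Since $s\le N$, this proves \eqref{SECOND}. \qed

\end{document}
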